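\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\ra}{\longrightarrow}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cD}{{\cal D}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\begin{document}

\begin{center}
{\bf KRICHEVER CORRESPONDENCE \\
AND THE DEGREE OF IRRATIONALITY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\par\bigskip

The theory of Burchnall, Chaundy and Krichever \cite{BC, K1} relates three
kinds of objects: pointed curves with a sheaf, subspaces of the field of
Laurent series, and commutative rings of ordinary differential operators. It
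shows that every algebraic curve is the spectral curve of a ring of scalar
operators of rank one, that is, of a ring with a single joint eigenfunction
for a general eigenvalue.

A.~N.~Parshin \cite{P} extended the relation between the first two kinds of
objects to surfaces, and D.~V.~Osipov \cite{O} to all dimensions. Much less is
known about the third. Scalar rings of rank one in several variables arise from
the Calogero--Moser systems \cite{CV, BEG}. A.~Nakayashiki \cite{N} represented
functions on a principally polarized abelian variety by matrix operators of
size $g!$. M.~Rothstein \cite{R} did the same for a Cohen--Macaulay variety
with a suitable ample divisor, the size being the degree of the divisor. In the
other direction, H.~Kurke, D.~V.~Osipov and A.~B.~Zheglov \cite{KOZ} attached
geometric data to scalar rings whose symbols have no common zero. They found
necessary conditions, for example that the divisor at infinity is unirational,
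and noted that it is unknown which data occur. There is a classification in a
larger, completed ring of operators \cite{Z}.

Here we ask which varieties are birational to spectral varieties of rank one,
and how large the matrices have to be. Nothing is assumed about the symbols.
To any $n$ principal parts on an $n$-dimensional variety $X$ we attach an
integer, their degree. It turns out that {\em the size of the matrices is
always such a degree}. Conversely, principal parts of degree $N$ give
commuting $N\times N$ matrices of fractional differential operators. For
surfaces and $N\ge 2$ these can be made differential operators, so that {\em a
surface is birational to a spectral surface of rank one and size $N\ge2$ if and
only if it carries two principal parts of degree $N$} (theorem 2 in section 2).

If $X$ has no holomorphic 1-forms, the answer takes a classical form in every
dimension. {\em The smallest size is the degree of irrationality of $X$, and
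scalar operators exist if and only if $X$ is rational} (theorem 3). With one
holomorphic 1-form, the scalar case leads to rational families of
Calogero--Moser spectral curves (theorem 4).

The main tool is a formula for the rank of a Baker--Akhiezer module over the
ring of differential operators (theorem 1 in section 1). For linear flows along
an ample divisor it is contained in \cite{N, R}. For an arbitrary ring the
leading terms have base points which move with the independent variables, and
one cannot simply pass to symbols. We overcome this by reducing modulo a large
prime and using the $p$-curvature \cite{Ka}.

We keep the finiteness condition of \cite[4.2]{BEG}, which provides a coherent
spectral sheaf. Rings of higher rank are not classified here. The remarks at
the end describe these limits.

\section{Baker--Akhiezer Modules}

Let $K$ be the field of fractions of $\C[[x_1,\dots,x_n]]$, let
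$D=K[\partial_1,\dots,\partial_n]$, and let $\cD$ be the skew field of
fractions of $D$. The rank $\rk_D M$ of a left $D$-module is the dimension of
$\cD\otimes_D M$. It is also the largest number of $D$-independent elements
of $M$.

Let $X$ be a smooth irreducible complex projective variety of dimension $n$
with function field $F$. The derivations $\partial_i$ act on the structure
sheaf of $X_K=X\times\Spec K$ through $K$, and they kill $F$.

For $n=1$ the Baker--Akhiezer function has an essential singularity
$\exp(x/z)$. It gives scalar operators because $1/z$ has one pole, and a
principal part with $N$ poles would give matrices of size $N$. We first extend
this count of poles to any dimension.
\par\smallskip
{\sc Definition 1}. Let $L\supset\C$ be a field. A {\em principal part} on
$X_L$ is a global section of the sheaf of rational functions modulo regular
ones. A {\em system} $\xi=(\xi_1,\dots,\xi_n)$ of principal parts defines a
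fractional ideal $\cO+\cO\xi_1+\dots+\cO\xi_n$. Choose a birational morphism
$\pi:Y\ra X_L$, with $Y$ smooth and projective, such that this ideal generates
on $Y$ an invertible sheaf $\cO(H)$, $H\ge0$. We put
$$\deg\xi=H^n .$$
The number does not depend on $Y$.
\par\smallskip
The $\xi_i$ generate the sheaf $\cO(H)/\cO=\cO_H(H)$. So they define a morphism
$$\phi:H\ra\PP^{n-1},\qquad \phi^*\cO(1)=\cO_H(H).$$
For a component $E$ of $H$ let $e_E$ be its multiplicity. Let $f_E$ be the
degree of $\phi|_E$, or zero if this map is not dominant.

\begin{lemma}
i) The divisor $H$ is nef and $\deg\xi=\sum_E e_Ef_E$.

ii) If all $\xi_i$ come from rational functions, then $\deg\xi$ is the degree
of the rational map to $\PP^n$ which they define (zero if it is not dominant).

iii) If $L=\C$ and $\xi_2,\dots,\xi_n$ come from rational functions, then
$\deg\xi$ is the number of poles of $\xi_1$ on the smooth completion of a
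general fibre of $(\xi_2,\dots,\xi_n)$.
\end{lemma}
{\sc Proof}. The divisor $H$ is effective and $\cO_H(H)$ is globally generated,
so $H$ is nef. Also $H^{n-1}\cdot E=f_E$. This gives i), and the argument is
valid in any characteristic. In case ii) the sections $1,\xi_1,\dots,\xi_n$
generate $\cO(H)$.

For iii) take local representatives $\xi_1^\alpha$, and $C^\infty$-functions
$c^\alpha$ with $c^\alpha-c^\beta=\xi_1^\alpha-\xi_1^\beta$. Then
$(1:\xi_1^\alpha-c^\alpha:\xi_2:\dots:\xi_n)$ is a $C^\infty$-map
$Y\ra\PP^n$. It pulls $\cO(1)$ back to $\cO(H)$, so its topological degree is
$H^n$. Its restriction $Y-H\ra\C^n$ is proper, and the degree can be computed
over a general line on which the last $n-1$ coordinates are constant. There it
equals the number of poles of $\xi_1$.
\par\smallskip
{\sc Definition 2}. A {\em flow} on $X$ consists of a nonempty open set
$U\subset X$ defined over $\C$, a line bundle $\cL$ on $X_K$, and commuting
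operators $\nabla_1,\dots,\nabla_n$ on $\cL|_{U_K}$ such that
$$\nabla_i(fs)=\partial_i(f)s+f\nabla_i s .$$
Two flows are {\em equivalent} if they become isomorphic over a smaller $U$.
The space
$$M=\Gamma(U_K,\cL)$$
is the {\em Baker--Akhiezer module} of the flow. It is a left $D$-module with a
commuting action of $\Gamma(U,\cO_X)$.

For a local frame $s$ of $\cL$ at any point of $X_K$ write
$\nabla_is=\omega_is$. A change of the frame adds a regular function to
$\omega_i$. Thus $\omega=(\omega_1,\dots,\omega_n)$ is a system of principal
parts on $X_K$. We call it the {\em polar part} of the flow, and $\deg\omega$
the {\em degree} of the flow.
\par\smallskip
The next statement is the usual construction of linear flows, compare
\cite{K1, N, R}.

\begin{prop}
Any $n$ principal parts $\xi_1,\dots,\xi_n$ on a smooth complex projective
variety form the polar part of a flow, defined outside their poles.
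\end{prop}
{\sc Proof}. Let $\xi_i^\alpha$ be local representatives, and let $Z$ be a
divisor bounding their poles. On the formal completion of
$X\times\Spec\C[[x]]$ along $x=0$ define a line bundle and operators by
$$s_\alpha=\exp\Big(\sum_i x_i(\xi_i^\alpha-\xi_i^\beta)\Big)s_\beta,\qquad
\nabla_is_\alpha=\xi_i^\alpha s_\alpha .$$
By Grothendieck's existence theorem the line bundle is algebraic. So are the
operators $\nabla_i:\cL\ra\cL(Z)$, since each is a linear map from the coherent
sheaf of first jets along $\partial_i$. The commutators $[\nabla_i,\nabla_j]$
and the differences $\omega_i-\xi_i$ are sections of coherent sheaves. They
vanish on the completion, hence they are zero. Now restrict to $X_K$.
\par\smallskip
We shall have to reduce arbitrary power series modulo primes. This is done by a
standard argument of differential algebra \cite{Ko}.

\begin{lemma}
Let $S\subset K$ be a finite set of nonzero elements. There is a subring
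$R\subset K$, stable under all $\partial_i$, in which the elements of $S$ are
invertible and which has the following property. For every large prime $p$
there are a field $K_p$ of characteristic $p$ with $n$ commuting derivations
and a homomorphism $R\ra K_p$ compatible with the derivations.
\end{lemma}
{\sc Proof}. Let $u_1,\dots,u_m$ be the elements of $S$ and their inverses.
Order the symbols $\partial^\alpha u_j$ by $|\alpha|$, then by $j$, then
lexicographically. The order is compatible with differentiation. Call a symbol
{\em dependent} if its value is algebraic over the field generated over
$\mathbb Q$ by its predecessors.

Let $w$ be dependent. Clear denominators in its minimal polynomial $f$ and put
$s_w=f'(w)\ne0$. Differentiating $f(w)=0$, we see that for $\alpha\neq0$ the
element $s_w\,\partial^\alpha w$ is an integer polynomial in the predecessors
of $\partial^\alpha w$. By Dickson's lemma there are finitely many dependent
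symbols $w_1,\dots,w_t$ of which all the others are derivatives. Put
$s=\prod s_{w_i}$.

The ring $R_1$ generated by $1/s$ and all $\partial^\alpha u_j$ is stable under
the derivations. Let $R_0$ be generated by $1/s$ and the finitely many symbols
not exceeding the largest $w_i$. Then $R_1$ is a polynomial ring over $R_0$,
the variables being the remaining symbols which are not dependent. Choose
$h\ne0$ such that $R_0[1/h]$ is smooth over $\Z$, and put $R=R_1[1/h]$. For
large $p$ the ring $R/pR$ is a nonzero finite product of domains. Derivations
kill idempotents, so they preserve the factors. Take for $K_p$ the field of
fractions of one factor.

\begin{theorem}
For every flow with $U$ affine,
$$\rk_D M=\deg\omega .$$
\end{theorem}
{\sc Proof}. Put $A=\Gamma(U,\cO_X)$ and $N=\rk_DM$. The complement of $U$ has
pure codimension one. Choose an effective divisor $Z$ on $X$ with support
$X-U$ which bounds the poles of all $\omega_i$.

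{\bf Step I}. The rank is finite. Indeed, the $\partial_i$ kill the local
equations of $Z$, so $\nabla_i$ maps $H^0(\cL(kZ))$ to $H^0(\cL((k+1)Z))$. If
$m$ independent elements lie in $H^0(\cL(cZ))$, then for all $k$
\begin{equation}
m\binom{k+n}{n}\le h^0(\cL((c+k)Z)).
\end{equation}
Letting $k\to\infty$ we get a bound for $m$ which does not depend on $c$.

{\bf Step II}. We reduce modulo $p$. Choose $\pi:Y\ra X_K$ and $H$ for the
system $\omega$, with $\pi$ an isomorphism over $U_K$. Let $\Sigma$ be the
reduced preimage of $X-U$ and $J$ the Jacobian divisor of $\pi$. Put
$$G=\pi^*Z+J+\Sigma ,$$
and fix an ample divisor $G'\ge G$.

These objects, the bundle $\cL$, a finite system of its frames and the
functions $\omega_i$ are given by finitely many elements of $K$. By lemma 2 we
can reduce them modulo all large primes. Taking $S$ large enough, we preserve
smoothness, irreducibility of $X$ and $Y$, ampleness, intersection numbers, and
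the fact that $1,\omega_1,\dots,\omega_n$ generate $\cO(H)$. The reductions of
$X,U,Z$ are defined over the constants of $K_p$. The multiplicities in the
reduction of $G$ are at most $G\cdot G'^{\,n-1}$, so we may assume that they
are less than $p$.

Write $A_p,M_p$ for the reductions of $A,M$. Let $D_p$ be the skew polynomial
ring $K_p[\partial_1,\dots,\partial_n]$ and $\cD_p$ its skew field. We claim
that, for $S$ large enough,
\begin{equation}
\rk_{D_p}M_p=N .
\end{equation}

Choose $D$-independent elements $m_1,\dots,m_N$ of $M$ and complete them to a
finite set of generators $m_j$ over $K\otimes A$. Fix finitely many defining
relations and expressions for all $\nabla_im_j$. Let $a_k$ be generators of the
algebra $A$. In the basis $m_1,\dots,m_N$ of $\cD\otimes M$ the $m_j$ become
rows $u_j$, and the $a_k$ become matrices $\rho_k$ acting on the right. The
following two statements hold.
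\begin{quotation}
a) The $\rho_k$ commute and satisfy the defining equations of $A$. The $u_j$
satisfy the defining relations of $M$ and the expressions for $\nabla_im_j$.

b) Each of the elements $m_j$ and $m_ja_k$ is sent to $Dm_1+\dots+Dm_N$ by a
nonzero operator.
\end{quotation}
An identity in $\cD$ is verified by passing to common denominators, that is, by
finitely many identities in $D$. Put all the nonzero coefficients which occur
into $S$. Then a) and b) remain true modulo $p$.

By a) there is a $D_p$-linear map $M_p\ra\cD_p^N$ which takes $m_1,\dots,m_N$
to the standard basis. By b) the span of $m_1,\dots,m_N$ in $\cD_p\otimes M_p$
is stable under $A_p$ and contains every $m_j$, so it is the whole space. This
proves (2).

{\bf Step III}. From now on we work over $K_p$ and keep the notation
$X,Y,H,G$ for the reductions. The maps $\partial_i^p$ are again derivations. So
$D'=K_p[\partial_1^p,\dots,\partial_n^p]$ is a skew polynomial subring of
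$D_p$, and $D_p$ is free of rank $p^n$ over it. A cyclic torsion $D_p$-module
has growth $O(k^{n-1})$, so it is also a torsion $D'$-module. Therefore
\begin{equation}
\rk_{D'}M_p=p^nN .
\end{equation}

The generators of $D'$ act by $T_i=\nabla_i^p$. Let $E$ be a component of
$\Sigma$ and $v$ its valuation. Take a frame $s_0$ of $\cL$ near the generic
point of $\pi(E)$, compute the $\omega_i$ in this frame, and put
$v(fs_0)=v(f)$. We show that for every rational section $s$
\begin{equation}
v(T_is-\omega_i^ps)\ \ge\ v(s)-v(G).
\end{equation}
The formula for the $p$-curvature reads
$$T_i(fs_0)=\big(\partial_i^pf+\omega_i^pf+(\partial_i^{p-1}\omega_i)f\big)s_0 .$$
The derivation $\partial_i$ preserves the sheaf $\cO(Z)$ on $X$. Hence
$$v(\partial_i^{p-1}\omega_i)\ge-v(\pi^*Z).$$

It remains to estimate $\delta=\partial_i^p$. Let $y_j$ be \'etale coordinates
on $X$ near the generic point of $\pi(E)$, defined over the constants. Let
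$z_j$ be \'etale coordinates on $Y$ near the generic point of $E$. Let
$\delta'$ be the derivation which agrees with $\delta$ on $K_p$ and kills the
$z_j$. It preserves $\cO_{Y,E}$. Since $\delta y_j=0$, we have
$$\delta=\delta'-\sum_j\delta'(y_j)\frac{\partial}{\partial y_j}.$$
By Cramer's rule, $\det(\partial y/\partial z)\,\delta$ preserves $\cO_{Y,E}$.
A derivation preserving this ring lowers $v$ by at most one. So
$v(\delta f)\ge v(f)-v(J)-1$, and (4) follows. The point of this estimate is
that its error term does not grow with $p$.

{\bf Step IV}. We prove that $N\le H^n$. By (4) the operators $T_i$ map
$H^0(Y,\cL(k(pH+G)))$ to the same space with $k+1$ in place of $k$. The union
of these spaces is $M_p$. As in (1), for $m$ elements independent over $D'$ we
get
$$m\binom{k+n}{n}\le h^0\big(Y,\cL((c+k)(pH+G'))\big).$$
The divisor $pH+G'$ is ample by lemma 1, so $m\le(pH+G')^n$. By (3) we have
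$N\le(H+G'/p)^n$ for all large $p$. Hence $N\le H^n$.

{\bf Step V}. We prove that $N\ge H^n$. Consider the components $E$ of $H$ with
$f_E>0$. For such a component let $\bar f$ denote the leading term of a
function $f$ in the graded ring $\kappa(E)[t,t^{-1}]$ of the valuation $v_E$.

Since $\phi|_E$ is dominant, $v_E(\omega_i)=-e_E$ for all $i$, and the
$\bar\omega_i$ are algebraically independent over $K_p$. The field
$\kappa(E)(t)$ has degree $e_Ef_E$ over $K_p(\bar\omega_1,\dots,\bar\omega_n)$.
So there are $p^ne_Ef_E$ homogeneous elements $\bar g_{E,j}$ which are linearly
independent over $K_p[\bar\omega_1^p,\dots,\bar\omega_n^p]$.

We have $pe_E>v_E(G)$. By (4), the operator $T_i$ multiplies leading terms by
$\bar\omega_i^p$. Put $w_E=v_E/(pe_E)$. If $Q\in D'$ has order $k$ in the
$T_i$ and symbol $\sigma$, then for every nonzero rational section $s$
\begin{equation}
w_E(Qs)=w_E(s)-k,\qquad
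\overline{Qs}=\sigma(\bar\omega_1^p,\dots,\bar\omega_n^p)\,\bar s .
\end{equation}

Let $C$ be the largest of the values $w_E(\bar g_{E,j})$. By weak approximation
there are functions $g_{E,j}$ with the given leading terms along $E$ and with
$w_{E'}(g_{E,j})>C$ for the other components $E'$ under consideration. Choose a
nonzero $s\in M_p$ such that all $g_{E,j}s$ lie in $M_p$.

Suppose that $\sum Q_{E,j}(g_{E,j}s)=0$, where the $Q_{E,j}\in D'$ are not all
zero. Let $k$ be their largest order, and let it be attained for the component
$E$. By (5) and the choice of the $\bar g_{E,j}$, the leading terms of the
summands with index $E$ cannot cancel along $E$. So $w_E$ of their sum is at
most $C-k+w_E(s)$. For every other summand $w_E$ is strictly larger, and we
have a contradiction.

Thus the $g_{E,j}s$ are independent over $D'$. Their number is $p^nH^n$ by
lemma 1. Now (3) gives $N\ge H^n$, and the theorem is proved.
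\par\smallskip
{\sc Remark 1}. Flows are easy to list. The polar part $\sum\omega_idx_i$ is a
closed 1-form with values in the space of principal parts on $X$. The
construction of proposition 1 applies to any such form which is regular at
$x=0$, if one puts its primitive in the exponent. The quotient of two flows
with the same polar part has no poles. Its class in $\Pic X$ then has zero
derivatives and is constant. So the two flows differ by a constant line bundle
and a closed scalar 1-form.

\section{Main Theorem}

The following fact about connections is standard.

\begin{lemma}
Let $B$ be a finitely generated complex algebra without zero divisors. Let $P$
be a $D\otimes B$-module which is finitely generated over $K\otimes B$. Then
$P[1/b]$ is locally free over $K\otimes B[1/b]$ for some nonzero $b\in B$.
\end{lemma}
{\sc Proof}. Let $\partial_i$ act on a system of generators by a matrix $a_i$.
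If a row $c$ is a relation, then so is $\partial_ic+ca_i$. Hence the Fitting
ideals of $P$ are stable under the $\partial_i$. In the first nonzero one take
a nonzero element $b=\sum f_j\otimes b_j$ with the least number of terms and
with $f_1=1$. Its derivatives are shorter, so they vanish. Therefore $b\in B$.
After inverting $b$ this Fitting ideal is the unit ideal and the previous one
is zero.
\par\smallskip
Matrices will act on rows from the right, so that they commute with the left
action of $\cD$.
\par\smallskip
{\sc Definition 3}. A {\em realization of size $N$} of the field $F$ is an
embedding of complex algebras $F\ra\Mat_N(\cD)$ with the following property.
There is a $(D,F)$-subbimodule $P\subset\cD^N$ which spans $\cD^N$ over $\cD$
and which is finitely generated and of rank one over $K\otimes F$.

Let $B\subset\Mat_N(D)$ be a finitely generated commutative algebra of
dimension $n$, whose nonzero elements are not zero divisors in $\Mat_N(D)$. Let
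$F$ be its field of fractions. We call $B$ a {\em ring of rank one} if
$P=D^N\otimes_BF$ is finitely generated and of rank one over $K\otimes F$. Such
a ring defines a realization of $F$. Its {\em spectral variety} is $\Spec B$.
\par\smallskip
The rank of $P$ is the number of joint eigenfunctions for a general eigenvalue.
Finite generation means that the singularities of the eigenvalue problem do not
move with the eigenvalue. It is the standing assumption of \cite[4.2]{BEG}. It
holds automatically for scalar rings whose symbols have no common zero, since
then ${\rm gr}\,D$ is finite over $K\otimes{\rm gr}\,B$. Commuting fractional
operators in one variable were studied in \cite{CHIY}.

For $n=1$ every point of a curve carries a principal part of degree one, and
this is why every curve is spectral \cite{K1}. In general we have the following.

\begin{theorem}
Let $X$ be a smooth projective variety of dimension $n$ with function field
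$F$, and let $N\ge1$.

i) The map $M\mapsto\cD\otimes_DM$ is a bijection from the equivalence classes
of flows of degree $N$ on $X$ to the conjugacy classes of realizations of $F$
of size $N$.

ii) A realization of size $N$ exists if and only if $X$ carries a system of
principal parts of degree $N$ defined over $\C$. In particular, such a system
exists if $X$ is birational to the spectral variety of a ring of rank one in
$\Mat_N(D)$.

iii) If such a system exists, then a realization can be chosen with
$P=M\otimes_BF$. Here $B\subset F$ is a finitely generated algebra with field
of fractions $F$, and $M\subset\cD^N$ is a finitely generated $D$-module stable
under $B$. For $n=2$ the module $M$ can be taken projective.

iv) Let $n=2$ and $N\ge2$. Then $X$ is birational to the spectral surface of a
ring of rank one in $\Mat_N(D)$ if and only if it carries a system of principal
parts of degree $N$.
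\end{theorem}
{\sc Proof}.

{\sc Step 1}. We define the map in i). Take a flow of degree $N$ with $U$
affine, and put $A=\Gamma(U,\cO_X)$. By theorem 1, $\cD\otimes M\cong\cD^N$.

The $D$-torsion of $M$ is stable under $A$. If it were nonzero, lemma 3 applied
to the quotient would show that some $M[1/b]$ is a torsion module. This is
impossible since $N>0$. So $M\subset\cD^N$. Nonzero elements of $A$ act
injectively on $M$, hence bijectively on $\cD^N$. We get a realization with
$P=M\otimes_AF$. It does not change if we shrink $U$.

{\sc Step 2}. The map is surjective. Given a realization, choose generators
$m_j$ of $P$. For a small affine open $U\subset X$, all $\partial_im_j$ lie in
the $K\otimes A$-module $M$ spanned by the $m_j$. So $M$ is a $D$-module. By
lemma 3 it becomes invertible after shrinking $U$. Since $X_K$ is smooth, it
extends to a line bundle on $X_K$, and we obtain a flow. The space $\cD M$ is
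stable under $A$, hence under $F$, so it equals $\cD^N$. By theorem 1 the flow
has degree $N$.

The map is injective. Let two flows on the same $U$ give modules $M,M'$ in the
same bimodule $\cD^N$. Every nonzero element of $M'$ has a nonzero $D$-multiple
in $M$, so $M\cap M'\ne0$. The quotients of $M$ and $M'$ by $M\cap M'$ have
rank zero over $K\otimes A$. By lemma 3, $M[1/b]=M'[1/b]$ for some $b\neq0$.
This proves i).

{\sc Step 3}. A system of degree $N$ over $\C$ gives a flow of degree $N$ by
proposition 1. Conversely, the polar part $\omega$ of a flow is a $K$-point of
the finite-dimensional space $H^0(X,\cO(Z)/\cO)^n$. Let $T$ be the smallest
complex subvariety containing it. A resolution of $\omega$ over $\C(T)$ extends
to a smooth family over an open subset of $T$, and $H^n$ is constant in this
family. So a general complex point of $T$ is a system of degree $N$. This
proves ii).

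{\sc Step 4}. Let $\xi$ have degree $N$. Pull it back to $Y$, take the flow of
proposition 1 on $W=Y-H$, and put
$$M=\Gamma(W_K,\cL)=\bigcup_{k\ge0}M_k,\qquad M_k=H^0(Y_K,\cL(kH)).$$
We have $\nabla_iM_k\subset M_{k+1}$ and
$$\bigoplus_{k\ge1}M_k/M_{k-1}\ \subset\
\bigoplus_{k\ge1}H^0\big(\PP_K^{n-1},\phi_*(\cL|_H)(k)\big).$$
Here $\nabla_i$ acts as multiplication by the $i$-th homogeneous coordinate.
The right side is finitely generated over the polynomial ring. Hence $M$ is
finitely generated over $D$.

The divisor $H$ is nef and $H^n>0$, so it is big. Therefore $\Gamma(W,\cO)$
contains a finitely generated algebra $B$ with field of fractions $F$. The
morphism $W\ra\Spec B$ is an isomorphism over some open set
$U=\Spec B[1/b]$. Thus $M[1/b]=\Gamma(U_K,\cL)$, and step 1 gives the required
realization.

{\sc Step 5}. Let $n=2$. The ring $D$ has global dimension two, so the double
dual $M^{**}\subset\cD^N$ is projective. It is stable under $B$. The quotient
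$M^{**}/M$ has the form ${\rm Ext}^2_D(M_1,D)$ with $M_1$ finitely generated.
Such a module has finite dimension over $K$ \cite[ch.~2]{Bj}. By lemma 3 it
vanishes after inverting an element of $B$. So we may replace $M$ by $M^{**}$,
and iii) is proved.

Finitely generated projective $D$-modules are stably free \cite[ch.~12]{MR}.
We also use Stafford's theorem \cite{St}, in the form proved for our field $K$
by Caro and Levcovitz \cite[\S 5]{CL}: for any $a,b,c\in D$ there are
$d,e\in D$ with $c\in D(a+dc)+D(b+ec)$. Thus $D$ has stable rank at most two,
and stably free modules of rank $N\ge2$ are free \cite[ch.~11]{MR}, see also
\cite{QR}. A basis of $M$ turns $B$ into a ring of rank one in $\Mat_N(D)$.
Together with ii) this proves iv).
\par\smallskip
Put $q=\dim H^1(X,\cO_X)$. A principal part has a class in $H^1(X,\cO_X)$, and
it comes from a rational function exactly when this class is zero. Recall that
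the {\em degree of irrationality} of $X$ is the least degree of a dominant
rational map from $X$ to $\PP^n$.

\begin{theorem}
i) Let $q=0$. Then $X$ is birational to the spectral variety of a ring of rank
one in $\Mat_N(D)$ if and only if there is a rational map of degree $N$ from
$X$ to $\PP^n$. So the least $N$ is the degree of irrationality of $X$, and
$N=1$ occurs if and only if $X$ is rational.

ii) Let the coefficients of a ring of rank one in $\Mat_N(D)$ be rational
functions of the $x_i$ and of exponentials of linear forms. Then its spectral
variety has a rational map of degree $N$ to $\PP^n$. For $N=1$ it is rational.
\end{theorem}
{\sc Proof}. For $q=0$ all principal parts come from rational functions. So the
condition in i) is necessary by theorem 2 and lemma 1.

Conversely, let $F$ have degree $N$ over $\C(\xi_1,\dots,\xi_n)$. Choose a
primitive element $y$ integral over $\C[\xi]$. The ring $B=\C[\xi,y]$ is free
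of rank $N$ over $\C[\xi]$. Identifying $\xi_i$ with $\partial_i$, we get
$K\otimes B=D\otimes_{\C[\partial]}B\cong D^N$. So $B$ is a ring of rank one,
with constant coefficients.

In case ii) the coefficients lie in a differential subfield $K_0\subset K$
which is purely transcendental over $\C$. The module $M=D^N[1/b]$ is defined
over $K_0$, and so we can take $\cL$ to be defined over $K_0$. Every
$K_0$-point of the Picard scheme of $X$ is constant, so $\cL$ comes from $X$. A
rational section of $\cL$ defined over $\C$ shows that the $\omega_i$ come from
rational functions. This property is preserved by the specialization in step 3,
and lemma 1 applies.
\par\smallskip
Thus no K3, Enriques or Godeaux surface is birational to the spectral surface
of a scalar ring of rank one. The same holds for smooth cubic threefolds, by
\cite{CG}. A very general hypersurface of dimension $n\ge2$ and degree
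$d\ge2n+1$ has degree of irrationality $d-1$ \cite{BD}. So the smallest
matrices for it have size exactly $d-1$.

We turn to $q=1$. Let $\sigma$ and $\zeta$ be the Weierstrass functions of an
elliptic curve $E=\C/\Lambda$, and write
$\zeta(z+\lambda)=\zeta(z)+\eta(\lambda)$. Let $S^0$ be the quotient of $\C^2$
by the translations $(z,k)\mapsto(z+\lambda,k+\eta(\lambda))$. It is an affine
line bundle over $E$. For a polynomial $h(t,k)$ with $t=(t_2,\dots,t_n)$ and
$\deg_kh\ge1$, the equation
\begin{equation}
h(t,\,k-\partial_z)\,\sigma(z)=0
\end{equation}
defines a hypersurface in $S^0\times\C^{n-1}$. For fixed $t$ it is a spectral
curve of the elliptic Calogero--Moser system \cite{K2}, in the form of
\cite{DP}. The description of such curves on a ruled surface which we use below
is due to Treibich and Verdier \cite{TV}.

\begin{theorem}
Let $q=1$. The field $F$ has a realization of size one if and only if $X$ is
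birational to an irreducible hypersurface (6). In particular, a spectral
variety of a scalar ring of rank one with $q=1$ is birational to such a
hypersurface.
\end{theorem}
{\sc Proof}. Complete $S^0$ to a ruled surface $S$ by a section $Z$, and let
$\Phi$ be the fibre over $z=0$. Then $Z^2=0$ and $Z\cdot\Phi=1$. The
multivalued function $k$ is a principal part on $S$ with a simple pole along
$Z$, and $k-\zeta(z)$ is a rational function.

The functions $\sigma^{-1}(k-\partial_z)^j\sigma$, $0\le j\le m$, are invariant
under the translations and form a basis of $H^0(S,\cO(mZ+\Phi))$. Indeed, the
leading coefficient in $k$ of any section is an elliptic function with at most
one simple pole. So it is constant, and we can use induction on $m$. Thus the
general fibre of (6) meets $Z$ once. By lemma 1 the system $(k,t)$ has degree
one on a smooth model of (6), and theorem 2 gives a realization.

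Conversely, let $\xi$ be a system of degree one on $X$, and let $a:X\ra E$ be
the Albanese map. The classes of the $\xi_i$ are not all zero, since $X$ is not
rational. The class of $a^*\zeta$ spans $H^1(X,\cO_X)$. After a linear change
of the $\xi_i$ we may assume that $\xi_1=\kappa+a^*\zeta$ and $\xi_j=t_j$ for
$j\ge2$, with $\kappa,t_j\in F$. The pair $(a,\kappa)$ defines a rational map
from $X$ to $S$, which pulls $k$ back to $\xi_1$.

By lemma 1 the preimage of $Z$ has degree one on the generic fibre of $t$,
which is a curve over $L=\C(t)$. So this fibre maps birationally onto a curve
$\Gamma\subset S_L$ with $\Gamma\cdot Z=1$. Hence $\Gamma$ is linearly
equivalent to $mZ$ plus the fibre over an $L$-point of $E$. This point is
constant, and a shift of $z$ moves it to zero. We have $m\ge1$ because $a$ is
not constant. So $\Gamma$ is given by a section of $\cO(mZ+\Phi)$ over $L$.
Clearing denominators, we get (6).
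\par\medskip
{\sc Example}. Let $\Gamma$ be a curve of genus $g$ with a point $Q$ and a
local parameter $z$ at $Q$. Apply proposition 1 to the principal parts
$z^{-1},\dots,z^{-n}$, and twist by a line bundle of degree $g-1$ without
cohomology. Let $M_1$ be the module of sections outside $Q$, filtered by the
order of the pole. Then ${\rm gr}\,M_1=wK[w]$ with $w=z^{-1}$, and $\partial_j$
acts on it as $w^j$.

Put $M=\bigwedge^n_KM_1$, as in the classical Wronskian construction. Then
${\rm gr}\,M$ consists of the antisymmetric polynomials in $w_1,\dots,w_n$
divisible by $w_1\cdots w_n$. It is free of rank one over the ring generated by
the power sums $\sum_iw_i^j$, $j\le n$. Hence $M\cong D$, and the functions on
${\rm Sym}^n(\Gamma-Q)$ form a scalar ring of rank one. For $n=g$ we see that a
Jacobian is birationally a spectral variety with $N=1$, to be compared with the
size $g!$ in \cite{N}. So the condition $q=0$ in theorem 3 cannot be omitted.
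\par\medskip
{\sc Remark 2}. The restriction to rank one is essential in theorem 3. Take the
scalar rings of two elliptic curves, in the variables $x_1$ and $x_2$. The
elements of their tensor product which are invariant under the involution $-1$
form a scalar ring of rank two. Its spectral surface is birational to a Kummer
surface.

{\sc Remark 3}. The finiteness condition of definition 3 is a real restriction.
It excludes the ring generated by $\partial_2$ and
$(\partial_2-x_1)\partial_1$, whose eigenfunctions
$(\mu-x_1)^{-\lambda}e^{\mu x_2}$ have a moving singularity. We make no claim
about such rings.

{\sc Remark 4}. For a surface with $q>0$ and a system of degree one, theorem 2
gives operators on a projective $D$-module of rank one. We do not decide when
this module can be chosen free. For $n>2$ and $q>0$ we likewise do not decide
when a realization comes from differential, rather than fractional, operators.

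\end{document}
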